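\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\En}{\mathscr{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{Vector-valued Poincar\'e and logarithmic Sobolev inequalities on matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a uniformly random basis of a matroid. We prove that if $(E,\|\cdot\|)$ is a Banach space of Rademacher type $2$, then every $E$-valued function $f$ on the set of bases satisfies
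\[
\Ex\big\|f(B)-\Ex f\big\|^2\leq \mathsf{C}\ \Ex\sum_{a\in B}\big\|f(B)-\Ex[f\,|\,B\setminus a]\big\|^2,
\]
where $\mathsf C$ depends only on the type $2$ constant of $E$. The same holds for every homogeneous measure with a log-concave generating polynomial, and the assumption on $E$ is necessary. For the discrete cube this is the quadratic case of the solution of Enflo's problem by Ivanisvili, van Handel and Volberg (2020). For $E=\R$ it is the spectral gap theorem of Anari, Liu, Oveis Gharan and Vinzant. We deduce vector-valued logarithmic Sobolev inequalities on matroids and find the order of the distortion of every basis exchange graph in every infinite-dimensional space of type $2$. We also show that if all pinnings of a spin system satisfy a scalar logarithmic Sobolev inequality, then the system satisfies the vector-valued inequality in every space of type $2$.
\end{abstract}

\maketitle

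\section{Introduction}

Let $U$ be a finite set, let $\mu$ be a probability measure on the $r$-element subsets of $U$ and let $B$ be a random set with law $\mu$. We call $r$ the rank of $\mu$ and write $p_a=\Pr\{a\in B\}$ for $a\in U$. If $\Pr\{S\subseteq B\}>0$, the \emph{link} $\mu_S$ is the law of $B\setminus S$ given that $S\subseteq B$. For a function $f$ from the support of $\mu$ to a real Banach space $(E,\|\cdot\|)$, put $f_S=\Ex[f(B)\,|\,S\subseteq B]$. The partial derivatives and the energy of $f$ are
\begin{equation}
\partial_af(B)=f(B)-f_{B\setminus a}\quad (a\in B)\qquad\text{and}\qquad \En_\mu(f)=\Ex\sum_{a\in B}\|\partial_af(B)\|^2 .
\end{equation}
The \emph{down-up walk} deletes a uniformly random element of $B$ and completes the remaining set according to its link. If $B'$ is obtained from $B$ by one such step, then $r\,\Ex\|f(B)-f(B')\|^2$ lies between $\En_\mu(f)$ and $4\En_\mu(f)$. We say that $\mu$ is \emph{log-concave} if its generating polynomial
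\begin{equation}
g_\mu(z)=\Ex\prod_{a\in B}z_a
\end{equation}
is log-concave on $(0,\infty)^U$. The uniform measure on the bases of any matroid is log-concave \cite{AOV21,BH20}, and so are weighted spanning tree measures and homogeneous determinantal measures. Finally, $E$ has Rademacher type $2$ with constant $T$ if
\begin{equation}
\Ex\Big\|\sum_i\e_ix_i\Big\|^2\leq T^2\sum_i\|x_i\|^2
\end{equation}
for every finite family of vectors $x_i\in E$, where the $\e_i$ are independent uniform signs.

In their proof of the Mihail--Vazirani conjecture, Anari, Liu, Oveis Gharan and Vinzant \cite[Theorem~1.1]{ALOV24} showed that the down-up walk of a log-concave measure has spectral gap at least $1/r$. Equivalently, every real-valued function $h$ satisfies
\begin{equation}\label{eq:alov}
\Var_\mu(h)\leq \En_\mu(h).
\end{equation}
The simplest example is the matroid whose bases contain one element from each of $r$ disjoint pairs. Its bases form the cube $\{-1,1\}^r$ and \eqref{eq:alov} is the classical Poincar\'e inequality. In this example the vector-valued problem goes back to Enflo \cite{Enf78}. It was settled by Ivanisvili, van Handel and Volberg \cite{IVV20}, whose theorem implies that \eqref{eq:alov} extends to $E$-valued functions on the cube, with a constant independent of $r$, if and only if $E$ has Rademacher type $2$.

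Cordero-Erausquin and Eskenazis \cite{CE23} then obtained the optimal vector-valued logarithmic Sobolev inequalities on the cube. They also observed that, for any Markov chain, a scalar logarithmic Sobolev inequality and a vector-valued Poincar\'e inequality together yield a vector-valued logarithmic Sobolev inequality. The vector-valued Poincar\'e inequality is therefore what is missing once one leaves the cube. In their one non-product example, the symmetric group, it is obtained from \cite{KN06} under the strictly stronger assumption of martingale type $2$.

The purpose of this article is to prove such inequalities under Rademacher type $2$ alone, for measures that have neither a product structure nor a group structure. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $T\geq1$ there is $\mathsf C(T)\in(0,\infty)$ with the following property. If $E$ is a Banach space of Rademacher type $2$ with constant $T$ and $\mu$ is a log-concave measure of any rank, then every $E$-valued function $f$ on the support of $\mu$ satisfies
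\begin{equation}\label{eq:main}
\Ex\big\|f(B)-\Ex f\big\|^2\leq \mathsf C(T)\,\En_\mu(f).
\end{equation}
\end{theorem}

The constant does not depend on the rank, on the size of the ground set or on the marginals $p_a$. Thus the down-up walk has nonlinear spectral gap at least a constant multiple of $1/r$ with respect to $E$, and this order cannot be improved even for $E=\R$. Linear functions on the cube show that type $2$ is necessary. We are not aware of an earlier proof of \eqref{eq:main} for general matroids even under martingale type $2$.

Denote by $L_2(\log L)(E)$ the Orlicz space associated with $t\mapsto t^2\log(e+t^2)$, and write $\Ent(h)=\Ex h\log h-\Ex h\log\Ex h$ for $h\geq0$. Theorem \ref{thm:main} can be combined with the observation from \cite{CE23} recalled above.

\begin{corollary}\label{cor:lsi}
Let $E$ and $\mu$ be as in Theorem \ref{thm:main}. If $\Ent(h^2)\leq K\En_\mu(h)$ for all real-valued $h$, then every $E$-valued $f$ satisfies
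\begin{equation}\label{eq:lsi}
\|f-\Ex f\|_{L_2(\log L)(E)}^2\leq L\big(K+\mathsf C(T)\big)\,\En_\mu(f),
\end{equation}
where $L$ is a universal constant. If $\mu$ is the uniform measure on the bases of a matroid with $n\geq2$ elements, one can take $K=L\log n$.
\end{corollary}

\subsection{From scalar to vector-valued inequalities for spin systems}
A part of the same argument shows that for spin systems no vector-valued hypothesis is needed, provided that the scalar hypothesis survives conditioning. Let $\mu$ be a probability measure on $\Sigma^n$, where $\Sigma$ is finite. Identifying $x\in\Sigma^n$ with the set $\{(i,x_i):1\leq i\leq n\}$ makes $\mu$ a measure of rank $n$. Its links are its \emph{pinnings}, obtained by fixing the values of some coordinates, and
\[
\En_\mu(f)=\sum_{i=1}^n\Ex\big\|f(x)-\Ex[f\,|\,x_j:\,j\neq i]\big\|^2
\]
is the energy of the Glauber dynamics. Such measures need not be log-concave.

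\begin{theorem}\label{thm:spin}
For every $K>0$ there is $\mathsf A(K)\in(0,\infty)$ with the following property. Let $\mu$ be a probability measure on $\Sigma^n$. Suppose that every pinning $\nu$ of $\mu$, including $\mu$ itself, satisfies
\begin{equation}\label{eq:pin-lsi}
\Ent_\nu(h^2)\leq K\En_\nu(h)
\end{equation}
for all real-valued $h$. If $E$ has Rademacher type $2$ with constant $T$, then every $E$-valued $f$ satisfies
\begin{equation}
\Ex\|f-\Ex f\|^2\leq\|f-\Ex f\|_{L_2(\log L)(E)}^2\leq \mathsf A(K)\,T^2\,\En_\mu(f).
\end{equation}
\end{theorem}

By work of Chen, Liu and Vigoda \cite{CLV21}, the hypothesis holds with $K$ independent of $n$ for spectrally independent Gibbs measures with bounded marginals on graphs of bounded degree. This covers, for example, the hard-core model at any fixed fugacity below the tree uniqueness threshold.

\subsection{Distortion of basis exchange graphs}
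The basis exchange graph $\mathsf G(\mathsf M)$ of a matroid $\mathsf M$ joins two bases when they differ by a single exchange. Its graph metric is $d(B,B')=|B\setminus B'|$. Let $\mathsf c_E(\mathsf G(\mathsf M))$ denote the infimum of those $D\geq 1$ for which some map $f$ into $E$ satisfies $d(B,B')\leq\|f(B)-f(B')\|\leq Dd(B,B')$ for all bases $B,B'$. Theorem \ref{thm:main} determines this quantity up to constants for every matroid.

\begin{corollary}\label{cor:distortion}
Let $E$ be an infinite-dimensional Banach space of Rademacher type $2$ with constant $T$. If $\mathsf G(\mathsf M)$ has diameter $\Delta\geq1$, then
\begin{equation}
\frac{\sqrt\Delta}{8\sqrt{\mathsf C(T)}}\leq \mathsf c_E\big(\mathsf G(\mathsf M)\big)\leq\sqrt\Delta .
\end{equation}
\end{corollary}

\section{Preliminary discussion}

\subsection{Earlier approaches}
Three methods are commonly used to prove vector-valued Poincar\'e inequalities. The first extrapolates from the scalar spectral gap, as in Matou\v{s}ek's argument \cite{Mat97} for $\ell_q$. It relies on special features of the target and applies to all Markov chains at once.

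The second uses martingales, either directly as in \cite{KN06} or through Markov type. Spaces of martingale type $2$ have Markov type $2$ \cite{NPSS06}, and the down-up walk of a log-concave measure mixes in $O(r\log r)$ steps \cite{ALOVV21}. For such spaces this gives \eqref{eq:main} with an additional factor $\log r$. Rademacher type $2$ does not suffice for this method. James \cite{Jam78} constructed nonreflexive spaces of type $2$, whereas nontrivial martingale type and, by a recent theorem \cite{OAI26}, even nontrivial Markov type force superreflexivity.

The third method is that of \cite{IVV20}. It uses an explicit formula which writes the gradient of the heat semigroup in terms of independent random variables. Gordin \cite{Gor} developed it for biased product measures and for the symmetric group; see also \cite{Sem26} for recent work on the semigroup method. No such formula is known for a general matroid. The proof of \eqref{eq:alov} instead bounds the eigenvalues of certain matrices attached to the links, and eigenvalue bounds do not pass to $\ell_2$-sums of Banach spaces.

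\subsection{About the proof}
We reveal the elements of $B$ in random order and average over the order. Random-reveal martingales were recently used by Areshidze \cite{Are26} to reprove the theorem of \cite{IVV20} on the cube. For us this step reduces the problem to estimating, in every link, the \emph{linear part}
\begin{equation}\label{eq:linear}
Z_f(B)=\sum_{a\in B}c_f(a),\qquad\text{where}\quad c_f(a)=f_{\{a\}}-\Ex f .
\end{equation}
On the cube, $Z_f$ is a sum of independent vectors and each $c_f(a)$ is an average of derivatives of $f$, so one can apply the type inequality at once. Both facts fail for matroids.

To restore independence, we show that $Z_f$ is dominated in every norm by the corresponding sum over independent samples. This follows from the log-concavity of $g_\mu$ and two deep results on empirical processes, due to Bednorz and Martynek \cite{BM22} and to Park and Pham \cite{PP24}.

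The second failure is more serious. Conditioning on $a\in B$ changes the law of all the other elements, and $c_f(a)$ records this indirect effect. We do not estimate the indirect effect vector by vector. We write it as $u(v_a)$, where $u$ is an operator from a Hilbert space to $E$ built from the derivatives of $f$, and the vectors $v_a$ depend only on $\mu$. The key point is that $|v_a|\leq1$ for every $a$, however small $p_a$ may be. We prove this by adding to the matroid a parallel copy of $a$ with infinitesimal weight and applying \eqref{eq:alov}, with its sharp constant, to the perturbed measure. A factorization argument of Pisier \cite{Pis86} then compares a random sum of the vectors $u(v_a)$ with a Gaussian sum, to which the type inequality applies.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Throughout, $L$ denotes a universal constant whose value may change from line to line. We discard the elements with $p_a=0$. Note that $\sum_ap_a=r$ and $\sum_ap_ac_f(a)=0$.

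A mean minimizes the mean square deviation. Hence, for a real-valued function $h$ and any real-valued function $b$ on the $(r-1)$-element sets,
\begin{equation}\label{eq:var}
\En_\mu(h)\leq\Ex\sum_{a\in B}\big(h(B)-b(B\setminus a)\big)^2 .
\end{equation}
The choice $b(A)=\|f_A-\Ex f\|$ gives
\begin{equation}\label{eq:contr}
\En_\mu\big(\|f-\Ex f\|\big)\leq\En_\mu(f).
\end{equation}

For an operator $u$ from a finite-dimensional Hilbert space $H$ to $E$, let $\ell(u)=(\Ex\|uG\|^2)^{1/2}$, where $G$ is a standard Gaussian vector in $H$. We use the standard comparison principle: if the covariance of one centered Gaussian vector in $E$ is dominated by that of another, then its $L_2(E)$ norm is also dominated.

Let $H_\mu$ be the Euclidean space indexed by the pairs $(B,a)$ with $\mu(B)>0$ and $a\in B$. For a real-valued $h$, define $Dh\in H_\mu$, and for an $E$-valued $f$, define $u_f:H_\mu\to E$, by
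\begin{equation}
Dh(B,a)=\sqrt{\mu(B)}\,\partial_ah(B),\qquad u_f(w)=\sum_{(B,a)}w(B,a)\sqrt{\mu(B)}\,\partial_af(B).
\end{equation}
Thus $|Dh|^2=\En_\mu(h)$ and $u_f^*\phi=D(\phi\circ f)$ for $\phi\in E^*$. Gaussian variables are symmetric, so type $2$ gives
\begin{equation}\label{eq:ell}
\ell(u_f)\leq T\En_\mu(f)^{1/2}.
\end{equation}

We begin with the reduction to linear parts. It does not use log-concavity.

\begin{lemma}\label{lem:reduction}
Suppose that $\Ex_\nu\|Z_F\|\leq M\En_\nu(F)^{1/2}$ for every link $\nu$ of $\mu$ of positive rank, including $\mu$ itself, and every $E$-valued function $F$ on the support of $\nu$. Suppose also that $\Var_\mu(h)\leq\lambda\En_\mu(h)$ for all real-valued $h$. Then every $E$-valued $f$ satisfies
\[
\Ex\|f-\Ex f\|^2\leq(4M^2+\lambda)\En_\mu(f).
\]
\end{lemma}

\begin{proof}
Order $B$ uniformly at random and let $S_k$ consist of its first $k$ elements. Then
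\[
f(B)-\Ex f=\sum_{k=0}^{r-1}\big(f_{S_{k+1}}-f_{S_k}\big).
\]
Given $B$ and $S_k$, the next element is uniform in $B\setminus S_k$. Averaging over the order, we get
\begin{equation}\label{eq:telescope}
f(B)-\Ex f=\sum_{k=0}^{r-1}\frac1{r-k}\,\Ex\Big[\sum_{a\in B\setminus S_k}\big(f_{S_k\cup a}-f_{S_k}\big)\,\Big|\,B\Big].
\end{equation}
Given $S_k=S$, the set $B\setminus S$ has law $\mu_S$, and the inner sum is the linear part of $F=f(S\cup\cdot)$ with respect to $\mu_S$. The derivatives of $F$ in the link coincide with those of $f$. So the energy of $F$ is the conditional expectation of $\sum_{a\in B\setminus S_k}\|\partial_af(B)\|^2$ given $S_k=S$, and its average over $S_k$ is $\frac{r-k}r\En_\mu(f)$. By \eqref{eq:telescope} and Jensen's inequality,
\[
\Ex\|f-\Ex f\|\leq M\En_\mu(f)^{1/2}\sum_{m=1}^r\frac1{\sqrt{mr}}\leq2M\En_\mu(f)^{1/2}.
\]
Finally, the variance of $\|f-\Ex f\|$ is at most $\lambda\En_\mu(f)$ by \eqref{eq:contr}.
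\end{proof}

For the rest of this section $\mu$ is log-concave. Since $g_\mu$ is affine in each variable, $\partial g_\mu/\partial z_a$ is the limit of $g_\mu/z_a$ as $z_a\to\infty$. Hence all links of $\mu$ are log-concave. In particular, $g_\mu$ is strongly log-concave in the terminology of \cite{ALOV24}, and \eqref{eq:alov} applies to $\mu$ and to its links.

At the point $(1,\ldots,1)$, the gradient of $\log g_\mu$ is $(p_a)$ and its Hessian is the covariance matrix of $\one_B$ minus $\mathrm{diag}(p_a)$. Concavity therefore gives, for $z\in(0,\infty)^U$ and $\theta\in\R^U$,
\begin{equation}\label{eq:tangent}
\Ex\prod_{a\in B}z_a\leq\exp\Big(\sum_ap_a(z_a-1)\Big)\qquad\text{and}\qquad\Var\Big(\sum_{a\in B}\theta_a\Big)\leq\sum_ap_a\theta_a^2 .
\end{equation}
These bounds are standard in the theory of entropic and spectral independence; see \cite{AJKPV22}.

\subsection{The indirect effect of an element}
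Split $c_f(a)=d_f(a)+y_f(a)$, where
\begin{equation}\label{eq:split}
d_f(a)=\Ex\big[\partial_af(B)\,\big|\,a\in B\big],\qquad y_f(a)=\Ex\big[f_{B\setminus a}\,\big|\,a\in B\big]-\Ex f .
\end{equation}
By Jensen's inequality, the direct term satisfies
\begin{equation}\label{eq:direct}
\sum_ap_a\|d_f(a)\|^2\leq\En_\mu(f).
\end{equation}
The next lemma describes the indirect term.

\begin{lemma}\label{lem:indirect}
There are vectors $v_a\in H_\mu$, $a\in U$, such that $y_f(a)=u_f(v_a)$ for every $E$-valued $f$, and
\begin{equation}\label{eq:frame}
\max_a|v_a|\leq1,\qquad\sum_ap_a\langle v_a,w\rangle^2\leq4|w|^2\quad\text{for all }w\in H_\mu .
\end{equation}
\end{lemma}

\begin{proof}
We first show that every real-valued $h$ and every $a\in U$ satisfy
\begin{equation}\label{eq:pointwise}
y_h(a)^2\leq\En_\mu(h).
\end{equation}
Assume that $\Ex h=0$ and write $y=y_h(a)$. Adjoin a new element $a'$ to $U$. For $\e>0$, let $(1+\e)\mu_\e$ be the sum of $\mu$ and $\e$ times the conditional law of $(B\setminus a)\cup a'$ given $a\in B$. The generating polynomial of $(1+\e)\mu_\e$ is
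\[
g_\mu+\frac{\e z_{a'}}{p_a}\,\frac{\partial g_\mu}{\partial z_a}.
\]
It is obtained from $g_\mu$ by substituting $z_a+\e z_{a'}/p_a$ for $z_a$, so $\mu_\e$ is log-concave.

Extend $h$ to a function $\tilde h$ which equals a constant $M$ on all sets containing $a'$. Then
\[
(1+\e)\Var_{\mu_\e}(\tilde h)=\Ex h^2+\e M^2-\frac{\e^2M^2}{1+\e}.
\]
Apply \eqref{eq:var} to $\mu_\e$, with $b(A)=M$ if $a'\in A$ and $b(A)=h_A$ otherwise. A set containing $a'$ contributes only through the deletion of $a'$, so
\[
(1+\e)\En_{\mu_\e}(\tilde h)\leq\En_\mu(h)+\e\,\Ex\big[(M-h_{B\setminus a})^2\,\big|\,a\in B\big]=\En_\mu(h)+\e M^2-2\e My+\e\kappa,
\]
where $\kappa=\Ex[h_{B\setminus a}^2\,|\,a\in B]$. Now use \eqref{eq:alov} for $\mu_\e$. The terms $\e M^2$ cancel, and we obtain
\[
2\e My\leq\En_\mu(h)+\e^2M^2+\e\kappa .
\]
Choosing $M=y/\e$ and letting $\e\to0$ proves \eqref{eq:pointwise}.

Next, by Cauchy--Schwarz and the second inequality in \eqref{eq:tangent},
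\[
\sum_ap_ac_h(a)^2=\Cov\Big(h,\sum_{a\in B}c_h(a)\Big)\leq\Var(h)^{1/2}\Big(\sum_ap_ac_h(a)^2\Big)^{1/2}.
\]
Thus $\sum_ap_ac_h(a)^2\leq\Var(h)\leq\En_\mu(h)$. Together with \eqref{eq:direct}, this gives
\begin{equation}\label{eq:bessel}
\sum_ap_ay_h(a)^2\leq4\En_\mu(h).
\end{equation}

By \eqref{eq:pointwise}, the map $Dh\mapsto y_h(a)$ is a well-defined linear functional of norm at most $1$ on the range of $D$. Let $v_a$ be the vector in that range which represents it. Applying \eqref{eq:bessel} to the orthogonal projection of $w$ onto the range of $D$ proves \eqref{eq:frame}. The identity $y_f(a)=u_f(v_a)$ follows by testing against functionals $\phi\in E^*$.
\end{proof}

\subsection{Comparison with independent samples}
Let $\pi$ be the probability measure on $U$ given by $\pi(a)=p_a/r$, and let $Y_1,Y_2,\ldots$ be independent with law $\pi$. We shall use two known results.

The first is the decomposition theorem for empirical processes \cite{BM22}, as stated in \cite[Theorem~6.8.3]{Tal21}. It involves Talagrand's functionals $\gamma_1$ and $\gamma_2$, about which we need only the following chaining bound \cite[Theorem~4.5.13]{Tal21}. If a process $(X_t)_{t\in I}$ satisfies
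\[
\Pr\{|X_s-X_t|\geq\tau\}\leq2\exp\Big(-\min\Big\{\frac{\tau^2}{\rho_2(s,t)^2},\frac{\tau}{\rho_1(s,t)}\Big\}\Big)
\]
for two metrics $\rho_1,\rho_2$ and all $\tau>0$, then $\Ex\sup_{s,t}|X_s-X_t|\leq L(\gamma_1(I,\rho_1)+\gamma_2(I,\rho_2))$.

\begin{proposition}[Bednorz--Martynek]\label{prop:bm}
Let $\F$ be a finite family of functions on $U$ with $\pi$-mean zero. There are families $\F_1\ni0$ and $\F_2$ such that $\F\subseteq\F_1+\F_2$ and
\[
\sqrt r\,\gamma_2\big(\F_1,L_2(\pi)\big)+\gamma_1\big(\F_1,L_\infty(\pi)\big)+\Ex\sup_{\varphi\in\F_2}\sum_{i=1}^r|\varphi(Y_i)|\leq L\,\Ex\max_{\varphi\in\F}\Big|\sum_{i=1}^r\varphi(Y_i)\Big|.
\]
\end{proposition}

The second is the solution of Talagrand's conjecture on selector processes \cite{PP24}.

\begin{proposition}[Park--Pham]\label{prop:pp}
Let $V$ be a finite set and let $W\subseteq V$ contain each element independently with probability $\rho\in(0,1)$. Let $\Phi(A)=\max_{\lambda\in\Lambda}\sum_{v\in A}\lambda(v)$, where $\Lambda$ is a finite family of nonnegative functions on $V$, not all zero. There is a collection $\mathscr G$ of subsets of $V$ with $\sum_{A\in\mathscr G}\rho^{|A|}\leq\frac12$ such that every set $A'$ with $\Phi(A')\geq L\,\Ex\Phi(W)$ contains a member of $\mathscr G$.
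\end{proposition}

\begin{lemma}\label{lem:domination}
If $c$ is a function from $U$ to a normed space and $\sum_ap_ac(a)=0$, then
\begin{equation}
\Ex\Big\|\sum_{a\in B}c(a)\Big\|\leq L\,\Ex\Big\|\sum_{i=1}^rc(Y_i)\Big\| .
\end{equation}
\end{lemma}

\begin{proof}
Let $s=\Ex\|\sum_{i\leq r}c(Y_i)\|$. Choose finitely many functionals of norm one which compute the norm on the span of the vectors $c(a)$ up to a factor $2$, and let $\F$ consist of their compositions with $c$. For a function $\varphi$ on $U$, put
\[
X_\varphi=\sum_{a\in B}\varphi(a)-\sum_ap_a\varphi(a).
\]
It suffices to show that $\Ex\max_{\F}|X_\varphi|\leq Ls$. Take $\F_1$ and $\F_2$ from Proposition \ref{prop:bm}. We may assume that $\F_2$ is finite.

By the first inequality in \eqref{eq:tangent}, whenever $|t|\,\|\varphi\|_\infty\leq1$ we have
\[
\log\Ex e^{tX_\varphi}\leq\sum_ap_a\big(e^{t\varphi(a)}-1-t\varphi(a)\big)\leq t^2r\|\varphi\|_{L_2(\pi)}^2 .
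\]
So the chaining bound applies, with $\rho_2$ equal to $2\sqrt r$ times the $L_2(\pi)$ distance and $\rho_1$ equal to twice the $L_\infty(\pi)$ distance. It gives $\Ex\sup_{\F_1}|X_\varphi|\leq Ls$.

For a multiset $A$ of elements of $U$, let $\Phi(A)=\max_{\varphi\in\F_2}\sum_{a\in A}|\varphi(a)|$, and put $m=\Ex\Phi(Y_1,\ldots,Y_r)$. Then $m\leq Ls$ and $\max_{\F_2}|X_\varphi|\leq\Phi(B)+m$. It remains to prove that
\begin{equation}\label{eq:positive}
\Ex\Phi(B)\leq Lm .
\end{equation}
We may assume that $m>0$. We first bound a median of $\Phi(B)$.

For $A\subseteq U$, apply \eqref{eq:tangent} with $z_a=1/p_a\geq1$ on $A$ and $z_a=1$ elsewhere. This shows that
\[
\Pr\{A\subseteq B\}\leq\prod_{a\in A}3p_a .
\]
Fix a small $\rho>0$ and split each $a$ into $\lceil3p_a/\rho\rceil$ copies. Let $\widetilde B$ be obtained from $B$ by replacing each element with a uniformly random copy, independently. Then $\Pr\{A\subseteq\widetilde B\}\leq\rho^{|A|}$ for every set $A$ of copies. Proposition \ref{prop:pp} and a union bound over $\mathscr G$ give
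\[
\Pr\{\Phi(B)\geq L\,\Ex\Phi(W)\}\leq\tfrac12 .
\]
As $\rho\to0$, the numbers of copies of the elements $a$ in $W$ converge to independent Poisson variables with means $3p_a$. Hence $\Ex\Phi(W)\to\Ex\Phi(Y_1,\ldots,Y_N)$, where $N$ is an independent Poisson variable with mean $3r$. Since $\Phi$ is monotone and subadditive, this limit is at most $m\,\Ex\lceil N/r\rceil\leq4m$. We conclude that
\begin{equation}\label{eq:median}
\Pr\{\Phi(B)>Lm\}\leq\tfrac12 .
\end{equation}

To pass from the median to the mean, we bound the variance of $\sqrt{\Phi(B)}$. If $\Phi(B)>0$ and $\varphi$ attains the maximum for $B$, then $0\leq\Phi(B)-\Phi(B\setminus a)\leq|\varphi(a)|$ for $a\in B$. Therefore
\[
\sum_{a\in B}\Big(\sqrt{\Phi(B)}-\sqrt{\Phi(B\setminus a)}\Big)^2\leq\frac{\sum_{a\in B}\varphi(a)^2}{\Phi(B)}\leq\max_{a\in B}\Phi(\{a\}).
\]
For $t>0$, let $\alpha$ be the sum of $p_a$ over all $a$ with $\Phi(\{a\})>t$. Then
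\[
\Pr\Big\{\max_{a\in B}\Phi(\{a\})>t\Big\}\leq\min\{1,\alpha\}\leq2\big(1-(1-\alpha/r)^r\big)=2\,\Pr\Big\{\max_{i\leq r}\Phi(\{Y_i\})>t\Big\}.
\]
Integrating in $t$ gives $\Ex\max_{a\in B}\Phi(\{a\})\leq2m$. By \eqref{eq:alov} and \eqref{eq:var}, it follows that $\Var\sqrt{\Phi(B)}\leq2m$. Together with \eqref{eq:median}, this implies $\Ex\sqrt{\Phi(B)}\leq\sqrt{Lm}+2\sqrt m$. Adding the variance to the square of this bound proves \eqref{eq:positive}.
\end{proof}

\subsection{Comparison with a Gaussian sum}
Recall that $E$ has cotype $q\in[2,\infty)$ with constant $C_q$ if $(\sum_i\|x_i\|^q)^{1/q}\leq C_q(\Ex\|\sum_i\e_ix_i\|^2)^{1/2}$ for all finite families in $E$. A space of type $2$ with constant $T$ has cotype $q$ with constant $C_q$, where $q$ and $C_q$ are finite and depend only on $T$ \cite{KT81}.

The next lemma is a form of Pisier's factorization theorem for $(q,p)$-summing operators on $C^*$-algebras \cite{Pis86}. We include the short proof, which follows his argument.

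\begin{lemma}\label{lem:state}
Let $E$ have cotype $q$ with constant $C_q$, let $H$ be a finite-dimensional Hilbert space and let $u:H\to E$ be linear. There is a linear functional $\omega$ on the operators on $H$, of norm one and nonnegative on positive semidefinite operators, such that every orthogonal projection $P$ satisfies
\begin{equation}\label{eq:state}
\ell(uP)^q\leq qC_q^q\,\ell(u)^q\,\omega(P).
\end{equation}
\end{lemma}

\begin{proof}
Assume that $u\neq0$. Call a finite family of operators $(b_i)$ on $H$ admissible if $\sum_ib_ib_i^*\preceq I$. Let $\Gamma$ be the supremum of $(\sum_i\ell(ub_i)^q)^{1/q}$ over all admissible families. If the $G_i$ are independent standard Gaussian vectors in $H$, then Minkowski's inequality, cotype and the comparison principle give
\[
\Big(\sum_i\ell(ub_i)^q\Big)^{1/q}\leq\Big(\Ex\Big(\sum_i\|ub_iG_i\|^q\Big)^{2/q}\Big)^{1/2}\leq C_q\Big(\Ex\Big\|u\sum_ib_iG_i\Big\|^2\Big)^{1/2}\leq C_q\ell(u).
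\]
Thus $0<\Gamma\leq C_q\ell(u)$.

Fix $\delta>0$ and an admissible family whose value is at least $(1-\delta)\Gamma$. Consider the seminorm
\[
N(b)=\Gamma^{-1}\Big(\sum_i\ell(ubb_i)^q\Big)^{1/q}.
\]
It satisfies $N(b)\leq\|b\|$ and $N(I)\geq1-\delta$. By the Hahn--Banach theorem there is a linear functional $\omega_\delta$ with $|\omega_\delta|\leq N$ and $\omega_\delta(I)\geq1-\delta$. The family consisting of $P$ and the operators $(I-P)b_i$ is admissible, so
\[
\ell(uP)^q\leq\Gamma^q\big(1-N(I-P)^q\big)\leq\Gamma^q\big(1-|\omega_\delta(I-P)|^q\big).
\]
Let $\omega$ be a limit point of $\omega_\delta$ as $\delta\to0$. Then $\|\omega\|=\omega(I)=1$. Since $\|I-2P\|\leq1$, we have $0\leq\omega(P)\leq1$ for every projection $P$. So $\omega$ is nonnegative on positive semidefinite operators, and \eqref{eq:state} follows from the inequality $1-(1-t)^q\leq qt$ for $t\in[0,1]$.
\end{proof}

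\begin{lemma}\label{lem:frame}
Let $E$, $H$ and $u$ be as in Lemma \ref{lem:state}. Let $V_1,\ldots,V_r$ be independent and identically distributed random vectors in $H$ taking finitely many values. Suppose that $|V_i|\leq1$ and $r\,\Ex\langle V_i,w\rangle^2\leq4|w|^2$ for all $w\in H$. Then
\begin{equation}
\Ex\Big\|\sum_{i=1}^r\e_iu(V_i)\Big\|\leq\mathsf B(q,C_q)\,\ell(u),
\end{equation}
where $\mathsf B(q,C_q)$ depends only on $q$ and $C_q$.
\end{lemma}

\begin{proof}
Let $A=\sum_iV_i\otimes V_i$, a random positive semidefinite operator. We claim that for every $n\geq1$,
\begin{equation}\label{eq:moments}
\|\Ex A^{2n}\|\leq M_n:=\prod_{k=0}^{n-1}(2k+10)^2 .
\end{equation}
Let $\mathscr H_k$ be the span of the $H$-valued functions of $(V_1,\ldots,V_r)$ that depend on at most $k$ of the variables. Let $\Ex_i$ denote averaging over $V_i$. By the Hoeffding decomposition, $\sum_i\Ex|F-\Ex_iF|^2\leq k\,\Ex|F|^2$ for $F\in\mathscr H_k$. Since $V_i$ is independent of $\Ex_iF$, such an $F$ satisfies
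\[
\Ex\langle AF,F\rangle\leq2\sum_i\Ex\langle V_i,\Ex_iF\rangle^2+2\sum_i\Ex|F-\Ex_iF|^2\leq(8+2k)\,\Ex|F|^2 .
\]
Thus the compression to $\mathscr H_{k+1}$ of multiplication by $A$ is a positive operator of norm at most $2k+10$. As $A$ maps $\mathscr H_k$ into $\mathscr H_{k+1}$, we get $\Ex|AF|^2\leq(2k+10)^2\,\Ex|F|^2$ for $F\in\mathscr H_k$. Iterating from a constant function proves \eqref{eq:moments}.

Put $P_0=I$ and, for $k\geq1$, let $P_k$ be the spectral projection of $A$ onto $(4^{k-1},\infty)$. Then $A\preceq\sum_{k\geq0}4^kP_k$. Rademacher averages are at most $\sqrt{\pi/2}$ times Gaussian averages. So, conditionally on the $V_i$, the comparison principle gives
\[
\Ex_\e\Big\|\sum_i\e_iu(V_i)\Big\|\leq\sqrt{\pi/2}\;\ell(uA^{1/2})\leq\sqrt{\pi/2}\,\sum_{k\geq0}2^k\ell(uP_k).
\]
Take $\omega$ from Lemma \ref{lem:state}. It depends on $u$ but not on the $V_i$. Let $n=\lceil q\rceil$. For $k\geq1$ we have $P_k\preceq4^{-2n(k-1)}A^{2n}$, so \eqref{eq:state}, Jensen's inequality and \eqref{eq:moments} yield
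\[
\Ex\,\ell(uP_k)\leq q^{1/q}C_q\ell(u)\big(\Ex\,\omega(P_k)\big)^{1/q}\leq(qM_n)^{1/q}C_q\ell(u)\,16^{-(k-1)}.
\]
Multiplying by $2^k$ and summing over $k$ completes the proof.
\end{proof}

We can now assemble the pieces.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:domination}, symmetrization and the splitting \eqref{eq:split},
\[
\Ex\|Z_f\|\leq L\,\Ex\Big\|\sum_{i=1}^r\e_id_f(Y_i)\Big\|+L\,\Ex\Big\|\sum_{i=1}^r\e_iy_f(Y_i)\Big\| .
\]
By type $2$ and \eqref{eq:direct}, the first expectation is at most
\[
T\Big(\sum_ap_a\|d_f(a)\|^2\Big)^{1/2}\leq T\En_\mu(f)^{1/2}.
\]
By Lemma \ref{lem:indirect}, $y_f(Y_i)=u_f(v_{Y_i})$ and the vectors $V_i=v_{Y_i}$ satisfy the hypotheses of Lemma \ref{lem:frame}. Using \eqref{eq:ell}, the second expectation is therefore at most
\[
\mathsf B(q,C_q)\,\ell(u_f)\leq\mathsf B(q,C_q)\,T\En_\mu(f)^{1/2}.
\]
Hence $\Ex\|Z_f\|\leq M\En_\mu(f)^{1/2}$ with $M=LT(1+\mathsf B(q,C_q))$, which depends only on $T$. The same bound holds in every link, because links are log-concave. Lemma \ref{lem:reduction} and \eqref{eq:alov} now give \eqref{eq:main} with $\mathsf C(T)=4M^2+1$.
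\end{proof}

\section{Logarithmic Sobolev inequalities and applications}

For $h\geq0$ one has the elementary estimates
\begin{equation}\label{eq:orlicz}
\Ex h^2\leq\|h\|_{L_2(\log L)}^2\leq L\big(\Ex h^2+\Ent(h^2)\big);
\end{equation}
see \cite[Section~4.3]{CE23}. As in \cite[Section~4]{CE23}, we apply them to $h=\|f-\Ex f\|$. By \eqref{eq:contr}, a scalar logarithmic Sobolev inequality with constant $K$ then implies
\begin{equation}\label{eq:boost}
\|f-\Ex f\|_{L_2(\log L)(E)}^2\leq L\big(\Ex\|f-\Ex f\|^2+K\En_\mu(f)\big).
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:lsi}]
Inequality \eqref{eq:lsi} follows from \eqref{eq:boost} and Theorem \ref{thm:main}. For the last assertion we use two known results. Cryan, Guo and Mousa \cite{CGM21} proved that the modified logarithmic Sobolev constant of the down-up walk is at least $1/r$. Salez, Tikhomirov and Youssef \cite{STY23} proved that, for a reversible chain, passing from the modified to the ordinary inequality costs a factor at most $L\log(1/\varrho)$, where $\varrho\leq\frac12$ is a lower bound for the nonzero transition probabilities. For the uniform measure on bases one can take $\varrho=n^{-2}$. The Dirichlet form of the walk is $\En_\mu/r$, so $K=L\log n$ is admissible.
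\end{proof}

\subsection{Proof of Theorem \ref{thm:spin}}
We shall use Talagrand's comparison theorem \cite[Section~2.10]{Tal21}. It says that if a random vector $\xi=(\xi_j)$ satisfies $\Ex e^{\langle\theta,\xi\rangle}\leq e^{K|\theta|^2/2}$ for all $\theta$, then for all vectors $c_j\in E$ and independent standard Gaussian variables $G_j$,
\begin{equation}\label{eq:talagrand}
\Ex\Big\|\sum_j\xi_jc_j\Big\|\leq L\sqrt K\ \Ex\Big\|\sum_jG_jc_j\Big\| .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:spin}]
Let $\nu$ be a pinning and let $x$ have law $\nu$. Let $J$ be the set of pairs $j=(i,\sigma)$ such that $i$ is not pinned and $p_j=\Pr\{x_i=\sigma\}>0$. Linearizing \eqref{eq:pin-lsi} around the constants gives
\begin{equation}\label{eq:spin-poincare}
\Var_\nu(h)\leq\tfrac K2\En_\nu(h).
\end{equation}
Applying \eqref{eq:pin-lsi} to the indicator of $\{x_i=\sigma\}$, whose energy is at most $p_j$, gives $p_j\geq e^{-K}$.

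Put $\xi_j=\one_{\{x_i=\sigma\}}-p_j$. For $\theta\in\R^J$, let $\theta_i$ be the block of coordinates that belong to the site $i$. Changing $x_i$ changes $\langle\theta,\xi\rangle$ by at most $\sqrt2\,|\theta_i|$. Apply \eqref{eq:var} to $h=e^{\langle\theta,\xi\rangle/2}$, taking for $b$ the minimum of $h$ over the possible values of the missing coordinate. This gives
\[
\Ent_\nu\big(e^{\langle\theta,\xi\rangle}\big)\leq K\En_\nu(h)\leq\tfrac K2|\theta|^2\,\Ex e^{\langle\theta,\xi\rangle}.
\]
Herbst's argument yields $\Ex e^{\langle\theta,\xi\rangle}\leq e^{K|\theta|^2/2}$. In particular, the covariance matrix of $\xi$ is at most $KI$.

For a real-valued $h$ we have $c_h(j)=\Cov(h,\xi_j)/p_j$. By the covariance bound and \eqref{eq:spin-poincare},
\begin{equation}\label{eq:spin-bessel}
\sum_{j\in J}c_h(j)^2\leq e^{2K}K\Var_\nu(h)\leq e^{2K}K^2\En_\nu(h).
\end{equation}
Now let $F$ be $E$-valued. Since $\sum_jp_jc_F(j)=0$, its linear part is $Z_F=\sum_j\xi_jc_F(j)$. Inequality \eqref{eq:spin-bessel}, applied to $h=\phi\circ F$ for all $\phi\in E^*$, says that the covariance of $\sum_jG_jc_F(j)$ is dominated by that of $Ke^Ku_F(G)$. Combining \eqref{eq:talagrand}, the comparison principle and \eqref{eq:ell}, we obtain
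\[
\Ex\|Z_F\|\leq LK^{3/2}e^K\ell(u_F)\leq LK^{3/2}e^K\,T\En_\nu(F)^{1/2}.
\]
This holds for every pinning, so Lemma \ref{lem:reduction} gives
\[
\Ex\|f-\Ex f\|^2\leq\big(LK^3e^{2K}T^2+K\big)\En_\mu(f).
\]
The theorem follows from \eqref{eq:orlicz} and \eqref{eq:boost}, since $T\geq1$ for any nonzero space.
\end{proof}

\subsection{Distortion of basis exchange graphs}

\begin{proof}[Proof of Corollary \ref{cor:distortion}]
The map $B\mapsto\one_B\in\ell_2(U)$ satisfies $|\one_B-\one_{B'}|^2=2d(B,B')$, so its distortion is at most $\sqrt\Delta$. Dvoretzky's theorem gives the upper bound.

For the lower bound, choose bases $B_0,B_1$ with $d(B_0,B_1)=\Delta$. Contract $B_0\cap B_1$ and delete the complement of $B_0\cup B_1$. The resulting minor has rank $\Delta$, its $2\Delta$ elements are the disjoint union of two bases, and its basis exchange graph is an isometric subgraph of $\mathsf G(\mathsf M)$.

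For positive weights $(z_a)$, the measure on the bases of this minor proportional to $\prod_{a\in B}z_a$ is log-concave. The marginal vectors of these measures fill the relative interior of the base polytope, and that polytope contains $(\frac12,\ldots,\frac12)$. So we can choose such a measure $\mu$ with $p_a(1-p_a)\geq\frac18$ for every $a$. If $B$ and $B'$ are independent with law $\mu$, then
\[
\Ex\, d(B,B')=\sum_ap_a(1-p_a)\geq\frac\Delta4 .
\]
Suppose that $f$ satisfies $d(B,B')\leq\|f(B)-f(B')\|\leq Dd(B,B')$ for all bases. Then $\|\partial_af\|\leq D$, so $\En_\mu(f)\leq\Delta D^2$. By Theorem \ref{thm:main},
\[
\frac\Delta4\leq\Ex\|f(B)-f(B')\|\leq2\big(\Ex\|f-\Ex f\|^2\big)^{1/2}\leq2D\sqrt{\mathsf C(T)\Delta}.\qedhere
\]
\end{proof}

\section{Further remarks}

\subsection{Quotients}
The lower bounds of \cite{CE23} for quotients of the cube have analogues for all matroids. Let $\mu$ be uniform on the bases of a matroid of rank $r$ with $n$ elements. Fix an equivalence relation on the bases with at least two classes, and let $\rho$ be the quotient metric. Let $\beta$ be the probability that one step of the stationary down-up walk changes the equivalence class. If a map on the quotient is $D$-Lipschitz, then by Jensen's inequality its lift $f$ satisfies $\En_\mu(f)\leq D^2r\beta$. Theorem \ref{thm:main} and Corollary \ref{cor:lsi} therefore show that the distortion of the quotient in $E$ is at least
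\[
\mathsf c(T)\,\max\bigg\{\frac{\|\rho\|_{L_2(\mu\times\mu)}}{\sqrt{r\beta}},\ \frac{\|\rho\|_{L_2(\log L)(\mu\times\mu)}}{\sqrt{r\beta\log n}}\bigg\},
\]
where $\mathsf c(T)>0$ depends only on $T$.

\subsection{Limitations of the method}
On the cube, \cite{IVV20} and \cite{CE23} give more than the quadratic inequalities considered here. They treat every type $p\in[1,2]$ and, with a Rademacher sum of the derivatives on the right-hand side, every space of finite cotype. Our argument does not reach these cases. The Gaussian sum defining $\ell(u_f)$ runs over all pairs $(B,a)$ at once, rather than over the derivatives at a single set $B$, and type $2$ is what we use to control it in \eqref{eq:ell}. We do not know whether Rademacher type $p\in(1,2)$ implies
\[
\Ex\|f-\Ex f\|^p\leq\mathsf C\,\Ex\sum_{a\in B}\|\partial_af(B)\|^p
\]
uniformly over all matroids. We also do not know whether $\mathsf C(T)$ in Theorem \ref{thm:main} can be taken proportional to $T^2$, as it can on the cube.

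\end{document}
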